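\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Def}{Def}

\title{A note on deformations of $K$-equivalent varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

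\begin{document}

\begin{abstract}
Wang conjectured that $K$-equivalent smooth projective varieties have canonically isomorphic deformation spaces. We construct this isomorphism, in every dimension and including the non-reduced structure, under a condition on the codimension two components of the exceptional loci. The condition holds for any two projective crepant resolutions of a variety. The main step is to show that crepant resolutions of affine varieties are unobstructed. For an arbitrary $K$-equivalence we identify the tangent and obstruction spaces, but we do not prove the conjecture in general.
\end{abstract}

\maketitle

\section{Introduction}

A birational map $X\dashrightarrow Y$ of smooth varieties is a \emph{$K$-equivalence} if it is resolved by proper birational morphisms
\[
X\xleftarrow{\ f\ }W\xrightarrow{\ g\ }Y
\]
from a smooth variety with $K_{W/X}=K_{W/Y}$. Flops and birational maps of smooth minimal models are the standard examples. Motivic integration shows that $K$-equivalent projective varieties share many numerical invariants, but it does not produce maps between objects attached to $X$ and $Y$.

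This paper concerns a conjecture that asks for such a map. Wang predicts that the deformation spaces of $X$ and $Y$ are canonically isomorphic, compatibly with the birational map~\cite[Section~4]{Wang}. We study the statement for the functors $\Def_X$ and $\Def_Y$ on Artinian local $\CC$-algebras. For projective varieties, an isomorphism of these functors gives an isomorphism of the formal Kuranishi spaces, nilpotents included.

\subsection{Transferring deformations} Let $U$ be the largest open set on which $X\dashrightarrow Y$ is an isomorphism, and let $Z_X$ and $Z_Y$ be its reduced complements. They have codimension at least two, since the support of $K_{W/X}$ is the exceptional locus of both $f$ and $g$. We say that a deformation of $X$ \emph{transfers to $Y$} if its restriction to $U$ extends to a deformation of $Y$. The extension is then unique.

Let $S$ be an irreducible component of $Z_Y$ of codimension two in $Y$.
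\begin{enumerate}
\item[(i)] Call $S$ \emph{contractible} if there are open sets $X^\circ\subset X$ and $Y^\circ\subset Y$, with $Y^\circ$ meeting $S$ and $\omega_{X^\circ}$ trivial, and projective birational morphisms
\[
X^\circ\to V\leftarrow Y^\circ
\]
to a normal affine variety, compatible with the birational map. These morphisms may contract divisors, and $V$ may have non-isolated singularities.
\item[(ii)] Call $S$ \emph{mobile} if there is a map $c:\PP^1\to S$, landing in the smooth locus of $Z_Y$, with the following properties. The degree of $c^\star\omega_Y$ is zero. Both summands of $c^\star N_{S/Y}$ have negative degree. All summands of $c^\star T_S$ have non-negative degree, and at least two have positive degree.
\end{enumerate}
The same definitions apply to $Z_X$, with the roles of $X$ and $Y$ exchanged. We place no condition on components of higher codimension.

\begin{customthm}{A}\label{thm: main}
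Let $X\dashrightarrow Y$ be a $K$-equivalence of smooth complex varieties. If every codimension two component of $Z_Y$ is contractible or mobile, then every deformation of $X$ over an Artinian local $\CC$-algebra transfers to $Y$. If the same condition holds for $Z_X$, transfer is an isomorphism
\[
\Def_X\xrightarrow{\ \sim\ }\Def_Y.
\]
In particular, this isomorphism exists for any two projective crepant resolutions of a normal variety with Cartier canonical divisor, and for any two birational smooth projective minimal models of general type.
\end{customthm}

\subsection{Discussion and context} A natural way to transfer a family is to run a minimal model program on its total space. This is not available over an Artinian base, and an obstructed deformation need not lie in any family over a smooth base. However, transfer is a local problem on $V$, and there the obstructions vanish.

\begin{customthm}{B}\label{thm: unobstructed}
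Let $X\to V$ be a projective birational morphism, with $V$ affine, $X$ smooth, and $\omega_X$ trivial. Every deformation of $X$ over an Artinian local $\CC$-algebra $A$ lifts along every surjection $A'\to A$ of such algebras.
\end{customthm}

Theorem~\ref{thm: main} falls short of the full conjecture. We do not claim that every $K$-equivalence satisfies its hypothesis. Without the hypothesis we prove the first order statement, Proposition~\ref{prop: first order}. The proof of that statement only uses a neighbourhood in $X$ of one fiber of $g$ at a time. Example~\ref{ex: pathology} shows that, in dimension four, such a neighbourhood is already insufficient at second order.

\subsection{Nearby mathematics} For threefolds the conjecture follows from the work of Koll\'ar and Mori on flops in families~\cite{KM92}. For compact hyperk\"ahler manifolds, see Huybrechts~\cite{Huy}. Kaledin studied symplectic flops in one-parameter families~\cite{Kal}, and Hara studied how tilting equivalences between crepant resolutions deform~\cite{Hara}. For isolated threefold singularities, unobstructedness of crepant resolutions is due to Gross~\cite{Gross}. Friedman and Laza study these local deformation problems further, for isolated singularities~\cite{FL}.

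Our proofs use several known ideas. The depth argument in codimension three goes back to Schlessinger~\cite{Sch}. The fact that obstructions annihilate de Rham classes is the Kodaira principle of Clemens and Manetti~\cite{Cle,Man}. Extending sections by restricting a minimal model program to the special fiber follows Nakayama~\cite{Nak} and de Fernex--Hacon~\cite{dFH}.

\subsection{Recent progress} Fujino and Sato give smooth minimal fourfolds that are not connected by smooth elementary flops~\cite{FS}. One therefore cannot reduce to elementary flops of smooth varieties, and this is why we allow arbitrary crepant contractions in (i). Our families live over excellent rings that are not of finite type over a field. There we rely on the vanishing theorems of Murayama~\cite{Mur} and the minimal model program of Lyu and Murayama~\cite{LM}.

\section{Deformations away from codimension two}

All varieties are complex, and $n=\dim X$. The letters $A,A'$ denote Artinian local $\CC$-algebras with residue field $\CC$. A surjection $A'\to A$ is \emph{small} if its kernel is killed by the maximal ideal of $A'$.

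\subsection{Extending across a closed set} Let $Y$ be smooth, let $Z\subset Y$ be closed of codimension at least two, and let $j:U\to Y$ be its complement. A deformation $U_A$ of $U$ \emph{extends at} $y\in Y$ if
\[
(j_\star\cO_{U_A})_y\to\cO_{Y,y}
\]
is surjective.

\begin{lemma}\label{lem: extension}
Restriction from deformations of $Y$ to deformations of $U$ is fully faithful. The points at which $U_A$ extends form an open set $Y'\supset U$, and $U_A$ is the restriction of a deformation of $Y'$. Every irreducible component of $Y\setminus Y'$ has codimension two.
\end{lemma}

\begin{proof}
For a deformation $Y_A$ of $Y$, the map $\cO_{Y_A}\to j_\star j^\star\cO_{Y_A}$ is an isomorphism, by normality and induction on the length of $A$. This proves the first claim.

Suppose $U_A$ extends at $y$. Lifting finitely many generators and shrinking, we find an affine neighbourhood $O$ of $y$ such that
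\[
\Gamma(U\cap O,\cO_{U_A})\to\Gamma(O,\cO_Y)
\]
is onto. The kernel is nilpotent and $O$ is smooth, so this map of $\CC$-algebras has a section. The resulting morphism $U_A|_{U\cap O}\to O\times\spec A$ of flat $A$-schemes reduces to an open immersion, so it is one. Thus $U_A$ extends over $O$. These local extensions glue by the first claim.

Finally, suppose a component of $Y\setminus Y'$ has codimension at least three. Choose an affine neighbourhood $O$ of its generic point that meets no other component. Then $H^1(O\cap Y',\cO)=0$, so every function on $O$ lifts to the deformation of $O\cap Y'$, again by induction on length. Hence $O\subset Y'$, a contradiction.
\end{proof}

\subsection{The obstruction to extending}\label{sec: obstruction} Let $A'\to A$ be small with kernel $J$. Let $U_{A'}$ be a deformation whose reduction $U_A$ extends to a deformation $Y_A$ of $Y$. On an affine open set $O\subset Y$, the deformation $Y_A$ lifts to $A'$, uniquely up to isomorphism. Comparing this lift with $U_{A'}$ gives a class in
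\[
H^1(U\cap O,T_Y)\otimes J=H^2_Z(O,T_Y)\otimes J.
\]
These classes are compatible with restriction, so they define a section
\[
o(U_{A'})\in H^0\big(Y,\cH^2_Z(T_Y)\big)\otimes J
\]
of the local cohomology sheaf. By Lemma~\ref{lem: extension}, it vanishes near $y$ exactly when $U_{A'}$ extends at $y$. It is functorial for maps of small surjections.

\subsection{First order deformations} We return to a $K$-equivalence $X\dashrightarrow Y$.

\begin{proposition}\label{prop: first order}
For every $K$-equivalence there are isomorphisms
\[
H^q(X,T_X)\cong H^q(Y,T_Y),\qquad q\geq 0,
\]
compatible with restriction to $U$. In particular, all first order deformations transfer.
\end{proposition}

\begin{proof}
Choose $W$ so that it contains $U$ as the complement of a simple normal crossings divisor $E$. Then $f^{-1}(Z_X)=E=g^{-1}(Z_Y)$ as sets. The Du Bois complexes~\cite{DB} fit into an exact triangle
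\[
Rf_\star\big(\Omega^{p}_W(\log E)(-E)\big)\to\underline\Omega^p_X\to\underline\Omega^p_{Z_X}\xrightarrow{+1}.
\]
Take $p=n-1$. The middle term is $\Omega_X^{n-1}$ since $X$ is smooth. The last term vanishes since $\dim Z_X<n-1$. The same holds for $g$. By $K$-equivalence, $f^\star\omega_X$ and $g^\star\omega_Y$ are the same subsheaf of $\omega_W$. So the vector bundle
\[
\mathcal T=\Omega^{n-1}_W(\log E)(-E)\otimes f^\star\omega_X^{-1}
\]
restricts to $T_U$ on $U$, and satisfies both $Rf_\star\mathcal T=T_X$ and $Rg_\star\mathcal T=T_Y$.
\end{proof}

\subsection{A second order pathology} Let $O\subset Y$ be affine and let $X'\subset X$ be an open set containing $f(g^{-1}(O))$. The restriction $H^1(X',T_X)\to H^1(U\cap O,T_U)$ factors through $H^1(g^{-1}(O),\mathcal T)=0$. So first order deformations of $X'$ extend over $O$. The next example shows that this fails at second order.

\begin{example}\label{ex: pathology}
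Consider the Mukai flop. Let $\mathbb G_m$ act with weights $(1,-1)$ on
\[
\{(x,y)\in\CC^3\times\CC^3:x_0y_0+x_1y_1+x_2y_2=0\}.
\]
Let $X=T^\star\PP^2$ be the quotient of $\{x\neq0\}$, and let $Y$ be the quotient of $\{y\neq 0\}$. The open set $O=\{y_2\neq0\}\subset Y$ is an affine space with coordinates
\[
b_i=y_i/y_2,\qquad u_i=x_iy_2,\qquad i=0,1,
\]
and $Z_Y\cap O=\{u_0=u_1=0\}$. The open set $X'=\{x_0\neq0\}\cup\{x_1\neq0\}$ contains $f(g^{-1}(O))$.

Deform $X'$ by regluing its two charts with translation by the one-form $t\phi\,d\log(x_1/x_0)$, where
\[
\phi=-x_2/x_0=b_0+b_1u_1/u_0.
\]
The gluing automorphism $\sigma$ fixes $u_0$ and $u_1$, and
\[
\sigma(b_0)=b_0-t\phi/u_0,\qquad\sigma(b_1)=b_1+t\phi/u_1.
\]
A lift of the function $b_1$ on $U\cap O$ is a function $F\equiv b_1\pmod t$, regular on $\{u_1\neq0\}$, such that $\sigma(F)$ is regular on $\{u_0\neq0\}$. Give $t$ and the $u_i$ degree one, and the $b_i$ degree zero. Since $\sigma$ is homogeneous, we may assume $F$ has degree zero. The condition modulo $t^2$ then forces
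\[
F\equiv b_1-tb_0/u_1+t^2G\pmod{t^3}
\]
with $G$ regular on $\{u_1\neq0\}$. It follows that
\[
\sigma(F)\equiv b_1+t\frac{b_1}{u_0}+t^2\Big(G+\frac{b_0}{u_0u_1}+\frac{b_1}{u_0^2}\Big)\pmod{t^3}.
\]
No choice of $G$ cancels the monomial $b_0/(u_0u_1)$. So $b_1$ does not lift modulo $t^3$, and the deformation does not extend over $O$.
\end{example}

For contractible components we will use that whole fibers of the contraction deform. For mobile components we will use that the obstruction is defined along complete curves in $Y$. Neither holds in the example.

\section{Deformations of a crepant contraction}

In the next two subsections, $\pi:X\to V$ is as in Theorem~\ref{thm: unobstructed}, and $\Omega$ is a generator of $\omega_X$. Grauert--Riemenschneider vanishing gives
\begin{equation}\label{eq: GR}
H^q(X,\cO_X)=H^q(X,\omega_X)=0,\qquad q>0,
\end{equation}
and likewise over every affine open subset of $V$.

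\subsection{Proof of Theorem~\ref{thm: unobstructed}} We may assume that the kernel $J$ of $A'\to A$ is one-dimensional. Let $\xi\in H^2(X,T_X)$ be the obstruction to lifting a deformation $X_A$. We must show that the contraction $\iota_\xi\Omega\in H^2(X,\Omega_X^{n-1})$ vanishes.

\smallskip
\noindent
\emph{Reduction to divisors.} Choose a projective birational morphism $h:\widetilde X\to X$ from a smooth variety, with a simple normal crossings divisor $E=\bigcup E_i$. We require that $E$ be the preimage of a closed subset of $V$ outside which $\pi h$ is an isomorphism. Pullback along $h$ is injective on $H^2(X,\Omega^{n-1}_X)$, since the trace map splits it. There is an exact sequence
\[
0\to\Omega^{n-1}_{\widetilde X}(\log E)(-E)\to\Omega^{n-1}_{\widetilde X}\to\bigoplus_i\omega_{E_i}\to0.
\]
Steenbrink's vanishing theorem~\cite{Ste} says that $R^q(\pi h)_\star\Omega^p_{\widetilde X}(\log E)(-E)=0$ for $p+q>n$. So the first term has no $H^2$, and it suffices to show that the restrictions
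\[
\eta_i=(h^\star\iota_\xi\Omega)|_{E_i}\in H^2(E_i,\omega_{E_i})
\]
vanish.

\smallskip
\noindent
\emph{Multiples of $\eta_i$ are exact.} Let $V'\subset V$ be an affine open set, with preimages $X'\subset X$ and $E_i'\subset E_i$. Let $\varphi$ be a regular function on $V'$. Since $\dim E_i=n-1$, a $\bar\partial$-closed form of type $(n-1,2)$ on $E_i'$ is closed. We claim that $\varphi\eta_i$ has zero image in $H^{n+1}(E_i',\CC)$.

By~\eqref{eq: GR}, the form $\varphi\Omega$ lifts to a relative $n$-form on $X'_A$. The analytification of $X'_A$ is given by a Maurer--Cartan element $\mu\in\mathcal A^{0,1}(X',T)\otimes\fm_A$. The lifted form is given by some $\alpha\in\mathcal A^{n,0}(X')\otimes A$, reducing to $\varphi\Omega$, such that $e^{\iota_\mu}\alpha$ is closed.

Lift $\mu$ and $\alpha$ arbitrarily to $A'$. The failure $\theta\in\mathcal A^{0,2}(X',T)\otimes J$ of the Maurer--Cartan equation is a Dolbeault representative of $\pm\xi|_{X'}$. We use the standard identity (see~\cite{Cle,Man})
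\[
e^{-\iota_\mu}\circ d\circ e^{\iota_\mu}=d+[\partial,\iota_\mu]\pm\iota_\theta.
\]
The first two terms on the right send forms of type $(n,0)$ to forms of type $(n,1)$. The form $d(e^{\iota_\mu}\alpha)$ has coefficients in $J$, so $e^{-\iota_\mu}$ fixes it. Therefore
\[
d(e^{\iota_\mu}\alpha)=\pm\iota_\theta(\varphi\Omega)+\gamma
\]
with $\gamma$ of type $(n,1)$. The pullback of $\gamma$ to $E_i'$ is zero for dimension reasons. This proves the claim.

\smallskip
\noindent
\emph{Taking residues.} Let $\rho:E_i\to B$ be the map onto the image of $E_i$ in $V$, and put $r=\dim B$. By Koll\'ar's theorem~\cite[Theorem~2.1]{Kol}, the sheaf $R^2\rho_\star\omega_{E_i}$ is torsion-free on $B$. It is therefore enough to show that $\eta_i$ vanishes over a general point $b\in B$.

Near such a point, $B$ is smooth and $\rho$ is smooth and projective of relative dimension $e=n-1-r$. Choose functions $s_1,\ldots,s_r$ on $V$ that restrict to local coordinates on $B$ centred at $b$. Near $b$ we can write
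\[
\eta_i=ds_1\wedge\cdots\wedge ds_r\otimes\bar\eta,
\]
where $\bar\eta$ is a holomorphic section of the Hodge subbundle whose fiber at $b$ is $H^{e,2}(\rho^{-1}(b))\subset H^{e+2}(\rho^{-1}(b),\CC)$.

Apply the claim to $\varphi=(s_1\cdots s_r)^{-1}$ on $V'=\{s_1\cdots s_r\neq 0\}$. Let $\delta$ be an $(e+2)$-cycle on $\rho^{-1}(b)$. Transporting it over a small torus $\{|s_1|=\cdots=|s_r|=\epsilon\}$ gives an $(n+1)$-cycle on $E_i'$. By Cauchy's formula, the integral of $\varphi\eta_i$ over this cycle is
\[
\pm(2\pi\sqrt{-1})^r\int_\delta\bar\eta(b).
\]
It vanishes for every $\delta$, by the claim. Hence $\bar\eta(b)=0$, and so $\eta_i=0$. \qed

\subsection{One-parameter families} Suppose that $X_k$, for $k\geq0$, is a compatible system of deformations of $X$ over $\CC[t]/(t^{k+1})$. We first construct its total space.

Put $R=\varprojlim H^0(X_k,\cO)$. By~\eqref{eq: GR}, this ring is $t$-adically complete and $R/(t^{k+1})=H^0(X_k,\cO)$. We may assume that $V$ is normal, so that $V=\spec R/(t)$. The ring $R$ is a quotient of an excellent regular ring $\CC[z_1,\ldots,z_N][[t]]$. It is therefore excellent, and we use the dualizing complex coming from this presentation.

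By~\eqref{eq: GR}, every line bundle on $X$ lifts compatibly to all $X_k$. Lifting an ample bundle and applying Grothendieck's existence theorem, we get a projective morphism
\[
\cX\to\spec R
\]
whose truncations are the $X_k$, with $H^0(\cX,\cO)=R$. Every line bundle on $X$ extends to $\cX$.

All closed points of $\cX$ lie on the smooth Cartier divisor $X=\{t=0\}$, so $\cX$ is regular and integral. The fiber over the generic point of $V$ is a single point. So $\cX\to\spec R$ is finite, hence an isomorphism, near that point. In particular it is birational. Finally, $\omega_{\cX}|_X=\omega_X$. By~\eqref{eq: GR} and the theorem on formal functions, $\Omega$ lifts to a section $\widetilde\Omega$ of $\omega_\cX$. This section does not vanish on $X$, so it vanishes nowhere.

We need three results about schemes projective over an excellent $\QQ$-algebra with a dualizing complex.
\begin{itemize}
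\item Projective log resolutions exist~\cite{Tem}.
\item If $\cW$ is regular and $\mathcal M$ is a relatively nef and big line bundle, then $H^q(\cW,\omega_\cW\otimes\mathcal M)=0$ for $q>0$~\cite{Mur}.
\item Let $(\cX,\Delta)$ be a $\QQ$-factorial klt pair that is birational to the base. Over a neighbourhood of any given point of the base, there is a finite sequence of $(K_\cX+\Delta)$-negative divisorial contractions and flips ending in a model on which the adjoint divisor is relatively nef~\cite{LM}.
\end{itemize}

\begin{proposition}\label{prop: sections}
Let $L$ be a line bundle on $X$ whose base locus has codimension at least two, and let $\cL$ extend it to $\cX$. Fix $v\in V$. After shrinking $\spec R$ around $v$, there is an $m>0$ such that
\[
H^0(\cX,\cL^{m})\to H^0(X,L^{m})
\]
is surjective.
\end{proposition}

\begin{proof}
Since $\cX$ is birational to the affine base, $\cL=\cO(D)$ for an effective divisor $D$. The pair $(\cX,\epsilon D)$ is klt for small rational $\epsilon>0$, and $K_\cX+\epsilon D\sim_\QQ\epsilon D$. Shrink the base and run the minimal model program
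\[
\cX=\cX^0\dashrightarrow\cX^1\dashrightarrow\cdots\dashrightarrow\cX^\ell.
\]
Let $D^i$ be the pushforward of $D$, and put $X^i=\{t=0\}\subset\cX^i$. No step extracts a divisor, and every step is an isomorphism over the generic point of $V$. So $X^i$ is an integral variety, projective and birational over $V$, and $\widetilde\Omega$ generates $\omega_{\cX^i}$. Let $\cU^i$ be the open set on which $\cX\dashrightarrow\cX^i$ is an isomorphism.

\smallskip
\noindent
\emph{Claim. The set $\cU^i$ contains every point of codimension at most one of $X$, and every such point of $X^i$.}

\smallskip
This is clear for $i=0$. Assume it for $i$, and choose $m$ with $mD^i$ Cartier. Sections of $L^m$ then extend to sections of $\cO(mD^i)$ on the normalization of $X^i$. Consequently $D^i$ has non-negative degree on every complete curve of $X^i$ that passes through a point of $\cU^i$ outside the base locus of $L$.

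The exceptional locus of the next contraction meets $X^i$ in a union of positive dimensional fibers, and these are covered by $D^i$-negative curves. It therefore meets $X^i$ in codimension at least two. So $\cU^{i+1}$ contains every point of codimension at most one of $X$.

Now let $P$ be a prime divisor on the normalization of $X^{i+1}$. Its generic point lies over a codimension two point of the normal scheme $\cX^{i+1}$. At that point $\cX^{i+1}$ is Cohen--Macaulay with trivial canonical sheaf. By adjunction, the dualizing sheaf of $X^{i+1}$ is generated there by the rational form $\Omega$. The dualizing sheaf of the normalization embeds in that of $X^{i+1}$, so
\[
\operatorname{ord}_P\Omega\leq0.
\]
The valuation $P$ has a centre on $X$, since $X\to V$ is proper. As $X$ is smooth, $\Omega$ vanishes along every divisor that is exceptional over $X$. Thus $P$ is a divisor on $X$, and its centre lies in $\cU^{i+1}$. This proves the claim.

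\smallskip
Choose a common log resolution $p:\cW\to\cX$ and $q:\cW\to\cX^\ell$ on which the strict transform $\widehat X$ of $X$ is smooth. Choose $m$ with $mD^\ell$ Cartier, and put $\mathcal M=q^\star\cO(mD^\ell)$. This bundle is nef and big over $R$. Every step of the program is $D$-negative, so the negativity lemma gives $q^\star D^\ell\leq p^\star D$. Thus $\mathcal M\subset p^\star\cL^m$, with equality over $\cU^\ell$.

Let $s\in H^0(X,L^m)$. By the claim, $s$ extends to a section of $\cO(mD^\ell)$ on the normalization of $X^\ell$. Hence $s\Omega$ is a section of $\omega_{\widehat X}\otimes\mathcal M$. Since $H^1(\cW,\omega_\cW\otimes\mathcal M)=0$, it is the residue of a section of
\[
\omega_\cW(\widehat X)\otimes\mathcal M\subset\omega_\cW(\widehat X)\otimes p^\star\cL^m.
\]
Push this section forward to $\omega_\cX(X)\otimes\cL^m$, and write it as $\widetilde s\,\widetilde\Omega/t$. Then $\widetilde s$ is a section of $\cL^m$ restricting to $s$.
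\end{proof}

\subsection{Contractible components} We now combine the last two subsections.

\begin{proposition}\label{prop: contractible}
Let $X\to V\leftarrow Y$ be projective birational morphisms to a normal affine variety. Assume that $X$ and $Y$ are smooth and $K$-equivalent, and that $\omega_X$ is trivial. Then every deformation of $X$ transfers to $Y$.
\end{proposition}

\begin{proof}
First consider a compatible system of deformations over the rings $\CC[t]/(t^{k+1})$. Choose a line bundle on $Y$ that is very ample over $V$, and extend it from $U$ to a line bundle $L$ on $X$. The powers of the two bundles have the same sections, so the base locus of $L$ lies in $Z_X$.

Let $y\in Y$ lie over $v\in V$, and apply Proposition~\ref{prop: sections}. Pick a section $s_0$ of $L^m$ that does not vanish at $y$. The coordinate ring of the affine open set $\{s_0\neq0\}\subset Y$ is generated by functions on $V$ and ratios $s/s_0$ of sections of $L^m$. The functions lift to $R$, and the sections lift to $\cX$. So all these generators lift to the deformation of $U\cap\{s_0\neq0\}$, to every order. By Lemma~\ref{lem: extension}, every member of the system transfers.

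Now let $X_A$ be arbitrary. Write $A$ as a quotient of $\Lambda=\CC[[t_1,\ldots,t_r]]$, and let $\fm\subset\Lambda$ be the maximal ideal. By Theorem~\ref{thm: unobstructed}, $X_A$ is induced by a compatible system of deformations $X_k$ over the rings $\Lambda/\fm^{k+1}$. Suppose $k$ is minimal such that $X_k$ does not transfer. Section~\ref{sec: obstruction} gives a nonzero element
\[
o\in H^0\big(Y,\cH^2_{Z_Y}(T_Y)\big)\otimes\fm^k/\fm^{k+1},
\]
which we view as a vector-valued homogeneous polynomial of degree $k$. Choose $a\in\CC^r$ with $o(a)\neq0$, and pull back the whole system along $t_i\mapsto a_it$. By functoriality of $o$, the resulting one-parameter system does not transfer modulo $t^{k+1}$. This contradicts the previous paragraph. So every $X_k$ transfers, and therefore so does $X_A$.
\end{proof}

\subsection{Mobile components} Here the obstruction vanishes for a simpler reason.

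\begin{lemma}\label{lem: mobile}
If $S\subset Z_Y$ is mobile, every global section of $\cH^2_{Z_Y}(T_Y)$ vanishes at the generic point of $S$.
\end{lemma}

\begin{proof}
Shrink $Y$ so that $Z_Y=S$ is smooth and still contains the image of $c$. Write $N$ for the normal bundle. The sheaf $\cH^2_S(T_Y)$ has an exhaustive increasing filtration by pole order, with graded pieces
\[
\operatorname{Sym}^jN\otimes\det N\otimes T_Y|_S,\qquad j\geq0.
\]
It suffices to show that these bundles have no nonzero sections.

Let $e=\deg c^\star T_S\geq2$. Since $\deg c^\star\omega_Y=0$, we have $\deg c^\star N=-e$. By hypothesis, every summand of $c^\star T_S$ and of $c^\star N$ has degree at most $e-1$. So neither $c^\star N$ nor $c^\star(\det N\otimes T_Y)$ has a nonzero section, and the same holds for a general deformation $c'$ of $c$. Both bundles are then sums of negative line bundles. Hence so is the pullback along $c'$ of each graded piece.

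Since $c^\star T_S$ is globally generated, the curves $c'$ sweep out a dense subset of $S$. A section of a graded piece vanishes on all of them, so it is zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: main}} We argue by induction on the length of the base. Let $A'\to A$ be small, and let $X_{A'}$ be a deformation whose reduction to $A$ transfers. By Lemma~\ref{lem: extension}, it suffices to show that $U_{A'}$ extends at the generic point of each codimension two component $S$ of $Z_Y$.

If $S$ is mobile, then $o(U_{A'})$ vanishes at that point by Lemma~\ref{lem: mobile}.

If $S$ is contractible, choose $X^\circ\to V\leftarrow Y^\circ$ as in the definition. The closure of the graph in $X^\circ\times_VY^\circ$ is proper over both factors. It is therefore the whole closure of the graph of $X\dashrightarrow Y$ over $X^\circ$, and also over $Y^\circ$. So $X^\circ\dashrightarrow Y^\circ$ is a $K$-equivalence and $U\cap X^\circ=U\cap Y^\circ$. Proposition~\ref{prop: contractible} shows that $U_{A'}$ extends over $Y^\circ$.

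Thus $X_{A'}$ transfers. Transfer is unique and commutes with base change, by Lemma~\ref{lem: extension}. If it exists in both directions, the two transfers are mutually inverse.

For two projective crepant resolutions, every component is contractible: take for $V$ a small affine open subset of the common base. Birational smooth projective minimal models of general type are crepant resolutions of their canonical model, whose canonical divisor is Cartier by the base point free theorem. This proves the last assertion. \qed

\end{document}
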